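\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\CZ}{\mathrm{CZ}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
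\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Sing}{Sing}

\title{Zariski's multiplicity question for symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zariski asked whether the multiplicity of a complex hypersurface is preserved by ambient homeomorphisms, and counterexamples have recently been announced. We prove that it is preserved by every homeomorphism which is a uniform limit of symplectic maps, in all dimensions and for arbitrary singularities. Such a homeomorphism preserves the dimension of every contact locus, and hence also the log canonical threshold, minimal log discrepancies and rationality.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\C\{x_1,\dots,x_n\}$, $n\geq2$, be a reduced power series vanishing at the origin, and let $X$ be its zero set. Zariski \cite{zariski} asked whether the homeomorphism type of the germ of the pair $(\C^n,X)$ determines the multiplicity of $f$. Counterexamples were announced in 2026 \cite{oai1,oai2}, so one would like to know which homeomorphisms do preserve the multiplicity. We approach this through the relation between arcs and symplectic dynamics.

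On the algebraic side, the multiplicity is the first of a sequence of invariants. The \emph{restricted $m$-contact locus} $\X_m(f)$ is the affine variety of $m$-jets $\gamma$ with $\gamma(0)=0$ and $f(\gamma(z))\equiv z^m \bmod z^{m+1}$. The multiplicity is the least $m$ for which $\X_m(f)\neq\varnothing$, and the dimensions of the $\X_m(f)$ determine the log canonical threshold and the minimal log discrepancies \cite{elm,emy}.

On the symplectic side, a homeomorphism is called \emph{symplectic} if it is a locally uniform limit of symplectic embeddings. For germs we only ask for this away from the origin, see Definition \ref{def-homeo}. Such maps need not be differentiable or Lipschitz. Their action on smooth submanifolds is rigid in some cases and flexible in others \cite{bo,hls}.

For isolated singularities, the two sides are linked by the following results.
\begin{enumerate}
\item McLean \cite{mclean} proved that the link of $f$, as a contact submanifold of the sphere, determines the multiplicity and the log canonical threshold. He recovers from Floer cohomology a sequence of numbers which are the codimensions of the contact loci. This is the closest precedent of our work.
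\item Fern\'andez de Bobadilla and Pe{\l}ka \cite{bp} extended this approach to show that $\mu$-constant families are equimultiple.
\item The Arc-Floer conjecture \cite{bbln} identifies $H_c^\bullet(\X_m)$ with the Floer homology of the $m$-th iterate of the monodromy. It was proved for plane curves by de la Bodega and de Lorenzo Poza \cite{curves}; see \cite{semihom} for semihomogeneous singularities.
\end{enumerate}

These Floer groups are built from a smooth link, and are compared by means of smooth maps. Neither is available in the situation of Zariski's question. Our main result needs neither.

\begin{theorem}\label{main}
Let $f,f'\in\C\{x_1,\dots,x_n\}$ be reduced and vanish at the origin, with zero sets $X,X'$, and let $\omega,\omega'$ be germs of K\"ahler forms. Suppose that a germ of symplectic homeomorphism $h:(\C^n,\omega,0)\to(\C^n,\omega',0)$ satisfies $h(X)=X'$. Then
\[
\dim\X_m(f)=\dim\X_m(f')\qquad\text{for every } m\geq1,
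\]
where $\dim\varnothing=-\infty$.
\end{theorem}

\begin{corollary}\label{main-cor}
In this situation $X$ and $X'$ have the same multiplicity and the same log canonical threshold, and $\mld(0;\C^n,qX)=\mld(0;\C^n,qX')$ for all $q>0$. Moreover, $X$ has rational singularities if and only if $X'$ does.
\end{corollary}

\begin{remark}
There is no hypothesis on the singular locus. For isolated singularities, an embedded contactomorphism of links gives rise to a symplectic homeomorphism (Proposition \ref{cone}), so McLean's theorem is a special case. The restriction to hypersurfaces is necessary: a symplectic homeomorphism of $(\C^3,0)$ can take a cuspidal curve to a line (Example \ref{codim-two}).
\end{remark}

Our argument controls the dimension of the contact loci but not their whole cohomology, and we do not prove the Arc-Floer conjecture. Together with that conjecture, Theorem \ref{main} suggests the following.

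\begin{conjecture}
Under the hypotheses of Theorem \ref{main}, $H_c^\bullet(\X_m(f))\cong H_c^\bullet(\X_m(f'))$ for all $m$.
\end{conjecture}

The proof characterizes $\dim\X_m$ in terms of Hamiltonians with compact support in the complement of $X$. These can be transported by an approximation of $h$, even though the approximation does not take $X$ to $X'$. Section 2 fixes notation. In Section 3 we show that arcs of contact order $m$ force periodic orbits with linking number $m$ and bounded index. In Section 4 we use a log resolution to construct Hamiltonians whose orbits satisfy the opposite bound. Section 5 compares the two bounds.

Several ingredients are borrowed. Theorem \ref{existence} has the form of the existence theorems of Biran, Polterovich and Salamon \cite{bps}. Its proof stretches a Floer neck as in Hofer and Viterbo \cite{hv}, and uses the estimate of the action on small spheres from \cite[Ch.~3]{hz}. The idea of constraining the jets of Floer curves at the singular point appears in McLean's talk \cite{slides}. The metrics of Section 4 are those of Carlson and Griffiths \cite{cg}, and they replace the models of the monodromy in \cite{bp,mclean}.

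\section{Preliminaries on arcs and Hamiltonians}

We write $\BB_r\subset\C^n$ for the closed Euclidean ball of radius $r$, $\DD\subset\C$ for the closed unit disk, and $\imath=\sqrt{-1}$. In Sections 2--4, $f$ is a nonzero germ vanishing at the origin and $X=f^{-1}(0)$.

\subsection{Contact loci and resolution data}

Let $\mathcal L_m\cong\C^{n(m+1)}$ be the space of $m$-jets in $\C^n$, regarded as polynomials of degree at most $m$. Put
\[
\Cont_m=\{\gamma\in\mathcal L_m\mid\gamma(0)=0,\ \ord(f\circ\gamma)=m\},
\]
and let $c_m(f)$ be its codimension in $\mathcal L_m$. We set $c_m(f)=\infty$ if $\Cont_m$ is empty or $m\leq0$. Rescaling the parameter shows that $\dim\X_m(f)=n(m+1)-c_m(f)-1$.

Let $\mu:Y\to U$ be a log resolution of $f$ over a small ball $U$. We take it to be a composition of blow-ups with smooth centers over $X$, starting with the blow-up of the origin. For the components $E_i$ of $\mu^{-1}(X)$ we write
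\[
N_i=\ord_{E_i}f,\qquad \nu_i=\ord_{E_i}K_{Y/U}+1,\qquad b_i=\ord_{E_i}(x_1,\dots,x_n).
\]
The following formulas are consequences of the change of variables formula for $\mu$.

\begin{proposition}[\cite{elm,emy}]\label{elm}
\begin{enumerate}[(i)]
\item $c_m(f)$ is the minimum of $\sum k_i\nu_i$ over the tuples of integers $k_i\geq0$ with $\sum k_iN_i=m$, $\sum k_ib_i>0$ and $\bigcap_{k_i>0}E_i\neq\varnothing$.
\item $\lct_0(f)=\inf_m c_m(f)/m$ and $\mld(0;\C^n,q\operatorname{div}f)=\inf_m(c_m(f)-qm)$. The second formula also holds along a closed analytic subset $S\subset X$, using jets with $\gamma(0)\in S$.
\end{enumerate}
\end{proposition}

\subsection{Periodic orbits}

Let $J$ be the complex structure and $d^cu=-\frac14du\circ J$, so that $dd^c|x|^2$ is the standard symplectic form. After a linear change of coordinates, a germ of K\"ahler form is $\omega=dd^c\varphi$ with $\varphi=|x|^2+O(|x|^3)$. We cut off the error term and assume that $\varphi$ is defined on $\C^n$, with a metric lying between one half and twice the Euclidean one. Put $\lambda=d^c\varphi$.

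For any K\"ahler metric, the Hamiltonian vector field of $H$ is $J\nabla H$, and
\begin{equation}\label{dc}
d^cu\,(J\nabla v)=\tfrac14\langle\nabla u,\nabla v\rangle .
\end{equation}
An \emph{orbit} of a Hamiltonian $H_t$, $t\in\R/\Z$, always means a $1$-periodic orbit. The \emph{action} of a loop $y$ is
\[
\A_H(y)=\int_y\lambda-\int_0^1H_t(y(t))\,dt .
\]
If $y$ avoids $X$, its \emph{linking number} $\lk_f(y)=\frac1\pi\int_yd^c\log|f|^2$ is the winding number of $f\circ y$. If $H\geq0$ is autonomous, an orbit of positive action is nonconstant, so it lies in $\{dH\neq0\}$.

We denote by $\hmu(y)$ the mean index of an orbit, and by $\CZ(y)$ its Conley--Zehnder index if it is nondegenerate. Both refer to the trivialization given by the coordinates of $\C^n$. They are normalized so that the loop $e^{2\pi\imath t}\in\mathrm{U}(1)$ has $\hmu=2$, and the origin has $\CZ=n$ for a small positive multiple of $|x|^2$. We use these facts from \cite{sz}:
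\begin{itemize}
\item $\hmu$ is a continuous, conjugation invariant function of a symplectic path, and the spectrum of the endpoint determines it up to a discrete ambiguity;
\item multiplying the path by a loop of Maslov index $k$ adds $2k$ to $\hmu$;
\item $|\hmu-\CZ|\leq n$.
\end{itemize}

\subsection{Symplectic homeomorphisms}

\begin{definition}\label{def-homeo}
A germ of homeomorphism $h:(\C^n,\omega,0)\to(\C^n,\omega',0)$ is \emph{symplectic} if, for some $R_0>0$, it is a uniform limit of smooth symplectic embeddings on every shell $\Sigma=\{r\leq|x|\leq R_0\}$ with $r>0$.
\end{definition}

Suppose that $\phi_k\to h$ on $\Sigma$. By degree theory, any compact subset of $h(\Int\Sigma)$ lies in $\phi_k(\Sigma)$ for large $k$, and $\phi_k^{-1}\to h^{-1}$ uniformly on it. So $h^{-1}$ is symplectic, and so is the germ of $h$ at any nearby point. Since $n\geq2$, the shell is simply connected. Hence each $\phi_k$ preserves actions and mean indices of orbits.

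\section{Periodic orbits from arcs}

Assume that $f$ is holomorphic near $\BB_{R_0}$. Multiplying it by a constant, we arrange that $|f(x)|\leq\min(1,|x|)$ there.

\begin{theorem}\label{existence}
Suppose that $c=c_m(f)<\infty$, and let $0<R<R_0$. There is $r_2\in(0,R)$ such that, for every $r_1\in(0,r_2)$, there are $a>0$ and a compact set $K\subset\{r_2\leq|x|\leq R\}\setminus X$ with the following property.

Let $H:\C^n\to[0,1]$ be smooth, compactly supported in $\{r_1<|x|<R_0\}\setminus X$, and equal to $1$ on $K$. Then $H$ has an orbit $y$ with
\[
\lk_f(y)=m,\qquad\A_H(y)\geq a,\qquad\hmu(y)\leq2c+1.
\]
\end{theorem}

We call a Hamiltonian $H_t$, possibly time-dependent, \emph{admissible} if it satisfies the conditions on $H$ above.

\subsection{Arcs with a Floer neck}

Let $\gamma_0$ be a smooth point of $\Cont_m$ on a component of codimension $c$, and let $Z\subset\mathcal L_m$ be the closure of that component. After rescaling the parameter, $\gamma_0(\DD)\subset\BB_{R/4}$ and the only zero of $f\circ\gamma_0$ in $\DD$ is the origin. Let $W\subset\mathcal L_m$ be a complex complement of $T_{\gamma_0}Z$. Choose a closed ball $W_0\subset W$ around $0$ so small that:
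\begin{itemize}
\item $\gamma_0+W_0$ meets $Z\cup\Cont_m$ only at $\gamma_0$;
\item each element of $\gamma_0+W_0$ maps $\DD$ into $\BB_{R/2}$, and $\partial\DD$ to a loop which avoids $X$ and has linking number $m$.
\end{itemize}

Besides $r_2$ and $a$, we will choose constants $0<\rho_0<\rho_1<\frac12$ and $\delta>0$, and set
\[
K=\{x\mid r_2\leq|x|\leq R,\ |f(x)|\geq\delta\}.
\]
Let $\sigma:\DD\to\C^n$ be continuous and holomorphic in the interior, with $\sup|\sigma|\leq\rho_1$. It will be used only for transversality. Write $\mathcal Cg(z)=\frac1\pi\int g(\zeta)(z-\zeta)^{-1}dA(\zeta)$ for the Cauchy transform.

\begin{definition}\label{solution}
Let $H_t$ be admissible and $T\geq0$. Given $(v,w,\rho)\in C^{2/3}(\DD,\C^n)\times W_0\times[\rho_0,\rho_1]$, put
\[
\gamma=\gamma_0+w+\sigma,\qquad u=\gamma+v,\qquad A=\{\rho e^{-2\pi T}\leq|z|\leq\rho\},
\]
and write $z=\rho e^{2\pi(s+\imath t)}$. The triple is a \emph{solution of length $T$} if
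\begin{enumerate}[(a)]
\item $v=\mathcal C\big(-\mathbf 1_A\nabla H_t(u)/4\pi\bar z\big)$;
\item the $m$-jet of $u$ at $0$ lies in $Z$;
\item the restriction of $u$ to $\{|z|\leq\rho e^{-2\pi T}\}$ has Euclidean area $4a$.
\end{enumerate}
\end{definition}

By (a), the map $v$ extends to $\C$, is of class $W^{1,p}_{\rm loc}$ for all $p<\infty$, is holomorphic off $A$, and vanishes at infinity. On $A$ the map $u$ satisfies Floer's equation
\begin{equation}\label{floer}
\partial_su+\imath\,\partial_tu+\nabla H_t(u)=0 .
\end{equation}
Thus $\A_H(u(s,\cdot))$ increases with $s\in[-T,0]$, at the rate $\int|\partial_su|^2dt$ measured in the metric of $\omega$.

\begin{lemma}\label{apriori}
One can choose $\rho_1$ and $r_2$, and then for each $r_1$ the constants $a,\rho_0,\delta$, so that every solution, for every admissible $H_t$ and all $T$ and $\sigma$, satisfies:
\begin{enumerate}[(i)]
\item $a\leq\A_H(u(s,\cdot))\leq1$ for $-T\leq s\leq0$;
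\item $u(\DD)\subset\BB_{R_0}$, and $f\circ u$ vanishes only at $0$, where it has order $m$;
\item $\rho_0<\rho<\rho_1$ and $w\notin\partial W_0$.
\end{enumerate}
Moreover, the Euclidean area of $\gamma_0|_{\rho\DD}$ equals $4a$ for exactly one $\rho\in(\rho_0,\rho_1)$.
\end{lemma}

\begin{proof}
We denote by $C$ constants depending only on $f,\omega,R,R_0,\gamma_0,W_0$. We will shrink $\rho_1$ finitely many times, in terms of these data only.

\emph{Step 1: the inner end of the neck.} The loop $y_-=u(-T,\cdot)$ bounds a holomorphic disk centered at $u(0)=0$, of Euclidean area $4a$. So $\int_{y_-}\lambda\geq2a$. This area is comparable to the squared $H^{1/2}$ norm of $y_-$, so the Sobolev inequality gives $\int|y_-|^4\leq Ca^2$. Since $H_t\leq|x|^4/r_1^4$,
\[
\A_H(y_-)\geq2a-Ca^2/r_1^4\geq a
\]
when $a$ is small in terms of $r_1$. We also take $4a$ smaller than the area of $\gamma_0|_{\rho_1\DD}$.

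\emph{Step 2: the outer end.} Let $y=u(0,\cdot)$ be the loop over $|z|=\rho$. Then $\A_H(y)\geq a$ by Step 1. Expand $v=\sum_{k\geq1}v_k(\rho/z)^k$ for $|z|\geq\rho$, and put $V^2=\sum k|v_k|^2$. Let $\kappa\geq2$ with $\kappa\rho_1\leq\frac12$. On $\{\rho\leq|z|\leq\kappa\rho\}$ the map $u$ is holomorphic, with Euclidean area at least $\frac34\pi V^2$, and so with $\omega$-area at least $V^2$. The loop over $|z|=\kappa\rho$ has length at most $C(\kappa\rho+V/\kappa)$. Stokes' theorem and the isoperimetric inequality give
\[
a+\int H_t(y)\,dt+V^2\leq C(\kappa^2\rho^2+V^2/\kappa^2).
\]
Fix $\kappa$ large enough to absorb the last term. We obtain
\begin{equation}\label{energy}
a+\int H_t(y)\,dt+V^2\leq C\rho^2,\qquad \A_H(y)\leq C\rho^2 .
\end{equation}
This proves (i). It also shows that $\rho>\rho_0$, if we choose $\rho_0$ with $C\rho_0^2<a$. Taking $\rho_0$ smaller if needed gives the last assertion of the lemma. Finally, \eqref{energy} implies
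\begin{equation}\label{close}
|v(z)|\leq C\rho\quad\text{for }|z|\geq2\rho,\qquad\|y-\gamma(0)\|_{L^2}\leq C\rho .
\end{equation}

\emph{Step 3: positivity of intersections.} By \eqref{close}, the loop $u|_{\partial\DD}$ lies in $\BB_R$, has linking number $m$, and satisfies $|f(u)|\geq1/C$. The map $u$ is holomorphic wherever its value is outside the support of $H$. So $u(\DD)\subset\BB_{R_0}$ by the maximum principle, and $f\circ u$ is holomorphic near each of its zeros. These zeros are therefore isolated and have positive multiplicities, with sum $m$. By (b) the multiplicity at $0$ is at least $m$. This proves (ii).

\emph{Step 4: the barrier $K$.} By (ii), the function $\log|f(u)/z^m|$ has the same mean on $|z|=\rho$ as on $|z|=1$. Hence
\begin{equation}\label{jensen}
\int_0^1\log|f(y(t))|\,dt\geq m\log\rho-C .
\end{equation}
By \eqref{energy}, the loop $y$ spends time at most $C\rho^2\leq\frac14$ in $K$. By \eqref{close} and Chebyshev's inequality, there is then a set of times of measure at least $\frac12$ on which $y\notin K$ and $|y-\gamma(0)|\leq C\rho$. In particular $|y|\leq R$ on this set. As $|f|\leq1$, inequality \eqref{jensen} gives a time $t_0$ in this set with $|f(y(t_0))|\geq\rho^{2m}/C$.

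Choose $\delta<\rho_0^{2m}/C$. Since $y(t_0)\notin K$, we must have $|y(t_0)|<r_2$. Therefore
\[
\rho^{2m}/C\leq r_2\qquad\text{and}\qquad|\gamma(0)|\leq r_2+C\rho .
\]
Choose $r_2<\min(R,\rho_1,\rho_1^{2m}/C)$. Then $\rho<\rho_1$ and $|\gamma(0)|\leq C\rho_1$.

\emph{Step 5: the boundary of the slice.} Suppose that solutions with $w\in\partial W_0$ existed for a sequence $\rho_1\to0$. Along a subsequence, $w\to w_\infty\in\partial W_0$. By \eqref{close}, $u$ converges to $\gamma_\infty=\gamma_0+w_\infty$ locally uniformly on $\DD\setminus0$. Step 4 gives $\gamma_\infty(0)=0$. By (ii) and Hurwitz's theorem, all $m$ zeros of $f\circ\gamma_\infty$ are at the origin. So $\gamma_\infty\in\Cont_m$, against the choice of $W_0$.
\end{proof}

\begin{lemma}\label{degree}
For every admissible $H_t$ and every $\sigma$, there are solutions of every length.
\end{lemma}

\begin{proof}
Consider the homotopy which starts at $T=0$, $\sigma=0$, scales $\sigma$ up to its given value, and then increases $T$ to its given value. The right-hand side of (a) depends continuously on all parameters and is bounded in $C^{3/4}$. So it is a compact map $\mathcal K$ with values in $C^{2/3}$, and we may restrict $v$ to a large ball.

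The jet in (b) and the area in (c) can be written in terms of the Fourier coefficients of $u(-T,\cdot)$. In this form they make sense for every $v\in C^{2/3}$, and define a continuous map $e$ with values in $\mathcal L_m\times\R$. The equations are
\[
v-\mathcal K(v,w,\rho)=0,\qquad e(v,w,\rho)\in Z\times\{4a\}.
\]
The set $Z\times\{4a\}$ is a Borel--Moore cycle of real codimension $2c+1$, which is the number of parameters $(w,\rho)$. By Lemma \ref{apriori}, no solution lies on the boundary of the domain. At the start of the homotopy $\mathcal K=0$, and there is a single solution, which has $w=0$ and is transverse.

We conclude as in Leray--Schauder theory. Approximate $\mathcal K$ uniformly by maps with values in a finite-dimensional subspace, vanishing at the start, and restrict $v$ to that subspace. By compactness, good approximations have no solutions on the boundary. Their intersection number with $\{0\}\times Z\times\{4a\}$ is thus $\pm1$ along the whole homotopy. So they have solutions, and a subsequence of these converges to a solution of the original problem.
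\end{proof}

\subsection{Stretching the neck}

\begin{proof}[Proof of Theorem \ref{existence}]
Suppose first that $H_t$ is admissible and that its orbits of action at least $a$ are nondegenerate. There are finitely many of them. For such an orbit $y$, consider the maps $u\in y+W^{1,p}((-\infty,0]\times\R/\Z)$, with $p>2$, and put
\[
\mathcal F_y(u,w,\rho,\sigma)=\big(\partial_su+\imath\,\partial_tu+\nabla H_t(u),\ \ \Pi u(0,\cdot)-(\gamma_0+w+\sigma)(\rho e^{2\pi\imath t})\big).
\]
Here $w\in W$, $0<\rho<\frac12$, and $\Pi$ is the projection onto the nonnegative Fourier modes.

The derivative of $\mathcal F_y$ in $u$ is Fredholm, and its index is $-\CZ(y)$ plus a constant \cite[\S2]{salamon}. To find the constant, take $\partial_s+\imath\,\partial_t-\theta$ with $\theta>0$ small, for which $\CZ=-n$. Its decaying solutions are spanned by the nonnegative modes, so the boundary value problem is invertible. Hence the index is $-n-\CZ(y)$.

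The full derivative of $\mathcal F_y$ at a zero is onto. Indeed, its image is closed. Variations of $\sigma$ are dense in the second factor, so an element of the annihilator has zero second component. Its first component, extended by zero to $s>0$, is then a weak solution of the adjoint equation on the whole cylinder. It vanishes by unique continuation \cite{fhs}. By the Sard--Smale theorem we can fix $\sigma$, with $\sup|\sigma|\leq\rho_1$, such that the zero set of each $\mathcal F_y(\cdot,\cdot,\cdot,\sigma)$ is a manifold of dimension
\begin{equation}\label{dimension}
2c+1-n-\CZ(y).
\end{equation}

Take solutions of lengths $T\to\infty$. They are uniformly bounded by Lemma \ref{apriori}, and $\nabla H_t$ is bounded. By elliptic estimates, a subsequence converges locally uniformly on $\DD\setminus0$, and smoothly for $s<0$. The limit solves \eqref{floer} for $s\leq0$, and its loops have action in $[a,1]$. So it has finite energy, and it converges exponentially, as $s\to-\infty$, to an orbit $y$ with $\A_H(y)\geq a$. This orbit lies in the support of $H$, hence avoids $X$. It is a uniform limit of loops with linking number $m$, so $\lk_f(y)=m$. The limit is a zero of $\mathcal F_y$, because $v$ has only negative modes on $|z|=\rho$. Thus \eqref{dimension} is nonnegative, and
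\[
\hmu(y)\leq\CZ(y)+n\leq2c+1 .
\]

Now let $H$ be as in the theorem. Its orbits of action at least $a$ fill a compact subset of $\{0<H<1\}$. A generic small time-dependent perturbation, supported near that subset, is admissible and satisfies the nondegeneracy assumption. Let the perturbation tend to zero in $C^\infty$. A subsequence of the orbits found above converges to an orbit of $H$, and the three conditions pass to the limit.
\end{proof}

\section{Hamiltonians from a resolution}

We now construct Hamiltonians for which the index bound of Theorem \ref{existence} is essentially reversed. It is important that the radius $r_1$ below does not depend on $a$ or $K$.

\begin{theorem}\label{model}
Let $R>0$ be small enough and $r_2\in(0,R)$. There is $r_1\in(0,r_2)$ with the following property.

For every $m\in\Z$, every $a>0$ and every compact $K\subset\{r_2<|x|<R\}\setminus X$, there is a smooth $H:\C^n\to[0,1]$, compactly supported in $\{r_1<|x|<4R\}\setminus X$ and equal to $1$ on $K$, such that every orbit $y$ with $\lk_f(y)=m$ and $\A_H(y)\geq a$ satisfies
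\[
\hmu(y)\geq2c_m(f)-\tfrac12 .
\]
In particular there is no such orbit if $c_m(f)=\infty$.
\end{theorem}

We take $R$ such that $4R<1$, $\BB_{4R}\subset U$, and $0.9|x|^2\leq\varphi\leq1.1|x|^2$ on $\BB_{4R}$. We work over $\BB_{4R}$, and identify the complement of $X$ with its preimage in $Y$.

\subsection{A family of cusp metrics}

Let $s_i$ be the canonical section of $\mathcal O(E_i)$. Given a Hermitian metric on this bundle, put $L_i=-\log\|s_i\|^2$. The form $\theta_i=dd^cL_i$ extends smoothly to $Y$. Some divisor $-\sum\alpha_iE_i$ is $\mu$-ample, and we may take all $\alpha_i>0$ by adding a multiple of $\operatorname{div}(f\circ\mu)$. After scaling down the $\alpha_i$, we can therefore choose the metrics so that
\[
\omega_Y=\omega-\sum\alpha_i\theta_i
\]
is a K\"ahler form on $Y$. Multiplying the metrics by small constants, we also get $L_i\geq1$ and $-\frac12\omega_Y\leq\sum\theta_i/L_i\leq\frac12\omega_Y$.

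Let $\tau\leq0$ be the product of $\eta\log|x|^2$ and a cut-off function which is supported in $\BB_{r_2}$ and equals $1$ near the origin. We fix $\eta>0$ so small that $dd^c\tau\geq-\frac14\omega$. The function $\tau+\eta\sum b_iL_i$ is smooth on $Y$. For $0<\eps\leq\frac14$ and $0\leq t\leq1$, define on the complement of $X$
\[
\psi_1=-\sum(\alpha_iL_i+\log L_i),\qquad\psi=\tau+\eps\psi_1,\qquad\lambda_t=d^c(\varphi+t\psi),\qquad\omega_t=d\lambda_t .
\]
Note that $\psi\leq\tau$, and that $\psi\to-\infty$ along $X$. The form $\omega_t$ is K\"ahler, with norm
\begin{equation}\label{metric}
|v|^2=\beta_t(v,Jv)+t\eps\sum_i\frac{|\partial L_i(v)|^2}{L_i^2},
\end{equation}
where $\beta_t=\omega+t\,dd^c\tau+t\eps(\omega_Y-\omega-\sum\theta_i/L_i)$ satisfies
\begin{equation}\label{beta}
\tfrac12\omega+\tfrac12t\eps\,\omega_Y\leq\beta_t\leq C\omega_Y .
\end{equation}
In this section, constants $C$ are independent of $t$ and $\eps$. We put $\ell=\log|f|^2$ and $e_i=\eta b_i+\eps\alpha_i$. The function $\ell+\sum N_iL_i$ is smooth on $Y$.

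\begin{lemma}\label{gradients}
With gradients and norms taken for $\omega_t$:
\begin{enumerate}[(i)]
\item $|\langle\nabla\varphi,\nabla\psi_1\rangle|+|\langle\nabla\varphi,\nabla\ell\rangle|\leq C(t\eps)^{-2/3}$ for $t>0$.
\item $|\nabla\psi|\geq|\psi|/C-C$.
\item For $t=1$, at points where $|\ell|$ is large enough in terms of $\eps$, we have $|\nabla\psi_1|\leq C|\nabla\ell|$ and $|\ell|\leq C|\nabla\ell|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\mu^{-1}(\BB_{4R})$ by finitely many charts in which $E_i=\{z_i=0\}$ for $i$ in a set $I$, and the other $L_i$ are bounded. For $j\in I$ let $\xi_j$ be the real vector field corresponding to $-z_j\partial_{z_j}$. Then $\partial L_i(\xi_j)=\delta_{ij}+O(|z_j|)$, the $\omega_Y$-norm of $\xi_j$ is $O(|z_j|)$, and $|z_j|\leq Ce^{-L_j/2}$.

(i) Let $v=\nabla\varphi$. By \eqref{beta} we have $|v|\leq C$, so \eqref{metric} gives
\[
t\eps|\partial L_j(v)|\leq C(t\eps)^{1/2}L_j\quad\text{for all }j.
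\]
For $j\in I$, the Hermitian product of $v$ and $\xi_j$ is $O(|z_j|)$, because $\varphi$ is smooth on $Y$. By \eqref{metric} it also equals $t\eps\,\partial L_j(v)/L_j^2+O(|z_j|)$. Hence
\[
t\eps|\partial L_j(v)|\leq CL_j^2e^{-L_j/2}\leq CL_j^{-2}.
\]
Use the first bound when $j\notin I$ or $L_j\leq(t\eps)^{-1/6}$, and the second otherwise. This gives $|\partial L_j(v)|\leq C(t\eps)^{-2/3}$. By \eqref{beta}, the derivative along $v$ of a fixed smooth function on $Y$ is at most $C(t\eps)^{-1/2}$. Statement (i) follows.

(ii) If $I$ is empty, $\psi$ is bounded. Otherwise choose $j\in I$ with $e_jL_j$ maximal. As $\eps\leq Ce_i$, we have $|\psi|\leq C(1+e_jL_j)$. The vector $\xi=L_j\xi_j$ satisfies $|\xi|\leq C$ and $-d\psi(\xi)\geq2e_jL_j-C$.

(iii) Choose $j$ with $L_j$ maximal. Then $|\ell|\leq CL_j$, and $|\nabla\psi_1|\leq CL_j/\sqrt\eps$ by \eqref{metric}. If $L_j$ is large in terms of $\eps$, the vector $\xi=L_j\xi_j$ satisfies $|\xi|\leq C\sqrt\eps$ and $|d\ell(\xi)|\geq L_j$. So $|\nabla\ell|\geq L_j/(C\sqrt\eps)$.
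\end{proof}

\begin{lemma}\label{embedding}
There is $r_1\in(0,r_2)$ such that, for every $K$ as in Theorem \ref{model} and all small enough $\eps$, there is a symplectic embedding
\[
\Theta:(\BB_{3R}\setminus X,\ \omega_1)\longrightarrow(\{r_1<|x|<4R\}\setminus X,\ \omega)
\]
with $K\subset\Theta(\BB_R\setminus X)$. The form $\Theta^*\lambda-\lambda_1$ is exact, and $\Theta$ preserves linking numbers and mean indices.
\end{lemma}

\begin{proof}
The Moser vector field of the family $\lambda_t$ is $V_t=-\frac14\nabla\psi$, the gradient being taken for $\omega_t$. We define $\Theta$ by following it backwards from $t=1$ to $t=0$.

Along a backward trajectory $\psi$ increases, so the trajectory stays away from $X$. Outside $\BB_{r_2}$ we have $\psi=\eps\psi_1$, so $|d\varphi(V_t)|\leq C\eps^{1/3}t^{-2/3}$ by Lemma \ref{gradients}(i). This is integrable in $t$. For small $\eps$, trajectories starting in $\BB_{3R}$ therefore stay in a compact subset of $\Int\BB_{4R}$, and $\Theta$ is defined. Exactness is Moser's argument. Linking numbers and the homotopy class of the trivialization are preserved by continuity in $t$.

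On a compact neighborhood of $K$ we have $V_t=O(\eps)$. So the forward flow takes $K$ into $\BB_R\setminus X$ when $\eps$ is small.

By Lemma \ref{gradients}(ii), a forward trajectory satisfies $\dot\psi\leq-\psi^2/C$ wherever $\psi\leq-C$. Hence there is a constant $B$, independent of $\eps$ and $K$, such that no trajectory starting in $\{\psi\leq-B\}$ at $t=0$ remains in $\BB_{4R}\setminus X$ until $t=1$. The image of $\Theta$ thus lies in $\{\psi>-B\}\subset\{\tau>-B\}$. Choose $r_1$ so that $\tau\leq-B$ on $\BB_{r_1}$.
\end{proof}

\subsection{The orbits}

From now on we use the metric $\omega_1$, and compute actions with $\lambda_1$. Fix a smooth nonincreasing function $\chi$ with values in $[0,1]$ such that $\chi(\varphi)$ equals $1$ on $\BB_{2R}$ and is supported in $\Int\BB_{3R}$. Fix a smooth nondecreasing function $g$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $M$, put
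\[
G_M=\chi(\varphi)\,g(\ell+M).
\]
It is compactly supported in $\Int\BB_{3R}\setminus X$. We fix $m$ and $a$, and call an orbit of $G_M$ \emph{relevant} if it has linking number $m$ and action at least $a$. Constants may now depend on $m$.

\begin{lemma}\label{short}
Let $\eps$ be small enough in terms of $m$ and $a$. Then for large $M$ all relevant orbits lie in $\Int\BB_{2R}$, and their lengths tend to $0$ as $M\to\infty$.
\end{lemma}

\begin{proof}
Along a relevant orbit $\dot y=v_1+v_2$, where $v_1=\chi g'J\nabla\ell$ and $v_2=g\chi'J\nabla\varphi$. Put $Q=\int\chi g'|\nabla\ell|^2dt$. By \eqref{dc},
\[
4\pi m=Q+\int g\chi'\langle\nabla\ell,\nabla\varphi\rangle\,dt ,
\]
so $Q\leq C\eps^{-2/3}$ by Lemma \ref{gradients}(i). Where $g'\neq0$ we have $|\ell|\geq M-1$, and Lemma \ref{gradients}(iii) applies. Hence $\int|v_1|\,dt\leq CQ/M$, which tends to $0$. Since $d\varphi(v_2)=0$, the oscillation of $\varphi$ along $y$ also tends to $0$.

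Suppose that $y$ meets $\{|x|\geq2R\}$. For large $M$ it then avoids $\BB_R$, so $\lambda_1=\lambda+\eps\,d^c\psi_1$ along $y$. By \eqref{dc} and Lemma \ref{gradients},
\[
\lambda(v_2)\leq0,\qquad\int|\lambda(v_1)|\,dt\leq\frac{CQ}M,\qquad\eps|d^c\psi_1(v_2)|\leq C\eps^{1/3},\qquad\eps\int|d^c\psi_1(v_1)|\,dt\leq C\eps Q .
\]
So the action of $y$ is at most $C\eps^{1/3}+CQ/M$. This is less than $a$ for $\eps$ small and then $M$ large, a contradiction. Thus $y$ lies in $\Int\BB_{2R}$, where $v_2=0$.
\end{proof}

We now fix $\eps$ so that Lemmas \ref{embedding} and \ref{short} hold and $\pi\eps|m|\max\alpha_i<a$.

\begin{lemma}\label{limit}
Let $y_M$ be relevant orbits of $G_M$ for a sequence $M\to\infty$. After passing to a subsequence, there are integers $k_i\geq0$ with $\sum k_iN_i=m$ and $\bigcap_{k_i>0}E_i\neq\varnothing$, such that
\[
\int_{y_M}\lambda_1\longrightarrow\pi\sum k_ie_i\qquad\text{and}\qquad\hmu(y_M)\longrightarrow2\sum k_i\nu_i .
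\]
\end{lemma}

\begin{proof}
By Lemma \ref{short}, $G_M=g(\ell+M)$ near $y_M$. So $y_M$ lies in a level set of $\ell$, and $\dot y_M=p_MJ\nabla\ell$ for a constant $p_M>0$. By the same lemma and \eqref{beta}, we may assume that the loops converge in $Y$ to a point $q\in\mu^{-1}(X)$. Let $I=\{i\mid q\in E_i\}$. Take coordinates $z$ centered at $q$ with $E_i=\{z_i=0\}$ for $i\in I$. Let $k_i$ be the winding number of $z_i$ along $y_M$ for $i\in I$, and let $k_i=0$ for the other divisors. Then $\sum k_iN_i=m$.

\emph{Step 1: rescaling.} Let $z^0=z(y_M(0))$ and $\Lambda_i=L_i(y_M(0))$ for $i\in I$, and put $\Lambda=\max\Lambda_i$. Every $\Lambda_i$ tends to infinity. We may assume that $\Lambda_i/\Lambda\to t_i\in[0,1]$, and then some $t_i$ equals $1$. Introduce holomorphic coordinates $\zeta$ by
\[
z_i=z_i^0\exp(\Lambda_i\zeta_i/\Lambda)\quad(i\in I),\qquad z_j=z_j^0+\zeta_j/\Lambda\quad\text{for the other coordinates}.
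\]
The following estimates and limits hold with all derivatives on compact subsets of $\zeta$-space. For $i\in I$ we have $\Lambda\,dz_i=\Lambda_iz_i\,d\zeta_i\to0$. A smooth function on $Y$ therefore differs from a constant by $O(1/\Lambda)$. It follows that
\[
L_i=\Lambda_i-2(\Lambda_i/\Lambda)\operatorname{Re}\zeta_i+O(1/\Lambda),\qquad\Lambda\,\partial L_i/L_i\longrightarrow-d\zeta_i .
\]
By \eqref{metric}, the metric of $\Lambda^2\omega_1$ converges to the orthogonal sum of $\eps\sum_{i\in I}|d\zeta_i|^2$ and a constant Hermitian metric in the other variables. Moreover $d\ell\to2\sum_{i\in I}N_it_i\,d\operatorname{Re}\zeta_i$. Therefore
\begin{equation}\label{translation}
\Lambda^{-2}J\nabla\ell\longrightarrow\frac2\eps\sum_{i\in I}N_it_i\frac{\partial}{\partial\operatorname{Im}\zeta_i}.
\end{equation}
The derivative of $\arg f$ along the left-hand side converges to a positive constant. Since $\arg f$ increases monotonically by $2\pi m$ along $y_M$, the numbers $p_M\Lambda^2$ are bounded, and we may assume that they converge. In the coordinates $\zeta$, the flow of $p_MJ\nabla\ell$ then converges to a flow by translations. By \eqref{translation}, $k_i$ converges to a nonnegative multiple of $N_it_i^2$. Being an integer, $k_i$ is eventually constant and nonnegative.

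\emph{Step 2: the action.} Near $q$, the function $\varphi+\psi$ is the sum of $\sum_{i\in I}(e_i\log|z_i|^2-\eps\log L_i)$ and a smooth function. Smooth forms on $Y$ and the forms $d^c\log L_i$ are bounded for $\omega_1$, and the length of $y_M$ tends to $0$. This gives the first limit.

\emph{Step 3: the index.} Let $\Phi_t$ be the linearized flow of $p_MJ\nabla\ell$ along $y_M$. The linearized flow of $G_M$ is
\[
\Phi_t\circ\big(1+t\,g''\,J\nabla\ell\otimes d\ell\big).
\]
Scaling the number $g''$ down to $0$ deforms it to $\Phi_t$ through symplectic paths. Their endpoints all fix $J\nabla\ell$, preserve $d\ell$, and induce the same map on $\ker d\ell/\R J\nabla\ell$. So they have the same spectrum, and the mean index does not change.

The frame $\partial/\partial\zeta$ is periodic along $y_M$, because it is a constant rescaling of $(z_i\partial_{z_i},\partial_{z_j})$. In this frame the path $\Phi_t$ converges to the constant path and $\Lambda^2\omega_1$ converges to a constant form, so the mean index tends to $0$. The determinant of this frame with respect to $\partial/\partial x$ is $\prod_{i\in I}z_i^{\nu_i}$ times a unit. Its winding number is $\sum k_i\nu_i$, which gives the second limit.
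\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Take $r_1$ from Lemma \ref{embedding}, and let $H=G_M\circ\Theta^{-1}$, extended by zero. It has the required support, and it equals $1$ on $K$ for large $M$. The orbits in the statement correspond to the relevant orbits of $G_M$.

Suppose that for arbitrarily large $M$ there is a relevant orbit with $\hmu<2c_m(f)-\frac12$, and apply Lemma \ref{limit}. Since $G_M\geq0$, we get
\[
a\leq\pi\sum k_ie_i\leq\pi\eta\sum k_ib_i+\pi\eps|m|\max\alpha_i .
\]
By the choice of $\eps$, this forces $\sum k_ib_i>0$. Proposition \ref{elm}(i) now gives $c_m(f)\leq\sum k_i\nu_i$. This contradicts $\hmu(y_M)\to2\sum k_i\nu_i$.
\end{proof}

\section{Comparing the two bounds}

We apply Theorem \ref{existence} to $f$ and Theorem \ref{model} to $f'$.

\begin{proposition}\label{comparison}
Let $h$ be a germ of symplectic homeomorphism with $h(X)=X'$. Suppose that there is a sign $\varsigma=\pm1$ with $\lk_{f'}(h\circ y)=\varsigma\lk_f(y)$ for all loops $y$ near the origin which avoid $X$. Then $c_{\varsigma m}(f')\leq c_m(f)$ for every $m\geq1$.
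\end{proposition}

\begin{proof}
We may assume that $c_m(f)<\infty$. Take $R_0$ so small that $f$ is holomorphic near $\BB_{R_0}$ and the hypotheses on $h$ hold there. Make the following choices in order.
\begin{enumerate}
\item A radius $R'$, small enough for Theorem \ref{model}, with $\BB_{4R'}\subset h(\Int\BB_{R_0})$.
\item A radius $R<R_0$ with $h(\BB_R)\subset\Int\BB_{R'}$. Theorem \ref{existence} provides $r_2$.
\item A radius $r_2'$ with $\BB_{r_2'}\subset h(\Int\BB_{r_2})$. Theorem \ref{model} provides $r_1'$.
\item A radius $r_1<r_2$ with $h(\BB_{r_1})\subset\BB_{r_1'}$. Theorem \ref{existence} provides $a$ and $K$.
\item A compact neighborhood $K'$ of $h(K)$ in $\{r_2'<|x|<R'\}\setminus X'$. Theorem \ref{model}, applied to $\varsigma m$, $a$ and $K'$, provides a Hamiltonian $H'$.
\end{enumerate}

Let $\Sigma=\{r_1\leq|x|\leq R_0\}$. The image under $h$ of the compact set $\partial\Sigma\cup(X\cap\Sigma)$ misses the support of $H'$. Choose a symplectic embedding $\phi$ of $\Sigma$ so close to $h$ that the same holds for $\phi$, that $\phi(K)\subset K'$, and that $\sup|\phi-h|$ is less than the distance from the support of $H'$ to $X'\cup\partial\BB_{4R'}$.

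Then $H=H'\circ\phi$, extended by zero, satisfies the hypotheses of Theorem \ref{existence}. Let $y$ be the resulting orbit. The loop $y'=\phi\circ y$ is an orbit of $H'$ with the same action and mean index. The straight homotopy from $y'$ to $h\circ y$ avoids $X'$, so $\lk_{f'}(y')=\varsigma m$. The two theorems give
\[
2c_{\varsigma m}(f')-\tfrac12\leq\hmu(y')=\hmu(y)\leq2c_m(f)+1 .
\]
The claim follows because the codimensions are integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The smooth points $x$ of $X$ such that $h(x)$ is a smooth point of $X'$ are dense in $X$. Near such a pair of points, both complements have first homology $\Z$, so $h$ multiplies local linking numbers by a sign. If this sign were $-1$, Proposition \ref{comparison} for the germ of $h$ at $x$ would give $\infty=c_{-1}(f')\leq c_1(f)=n$. So it is $+1$.

Small meridians at these points generate the first homology of the complement of $X$ in a small ball. Hence $h$ preserves all linking numbers, and Proposition \ref{comparison} gives $c_m(f')\leq c_m(f)$. The same argument for $h^{-1}$ gives equality.
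\end{proof}

\begin{remark}
Sections 3 and 4 do not use that $f$ is reduced. So Theorem \ref{main} also holds for nonreduced $f$ and $f'$, provided that $\ord_xf=\ord_{h(x)}f'$ for $x$ in a dense subset of $X$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{main-cor}]
We have $\mult_0f=\min\{m\mid c_m(f)<\infty\}$. Together with Proposition \ref{elm}(ii), this gives the numerical statements.

The hypersurface $X$ has rational singularities if and only if $(\C^n,X)$ is purely log terminal \cite[\S7, \S11]{kollar}, that is, if and only if $\mld(\Sing X;\C^n,X)>0$. Theorem \ref{main} applies at every point near the origin. So $h$ takes $\Sing X$ to $\Sing X'$, and it takes the constructible set
\[
S_{m,k}=\{x\in\Sing X\mid c_m(f)\text{ computed at }x\text{ equals }k\}
\]
to the corresponding set for $f'$. Homeomorphic constructible sets have the same dimension. The jets of contact order $m$ based in $\Sing X$ have codimension $\min_k(k-\dim S_{m,k})$, which is thus the same for $f$ and $f'$. We conclude by Proposition \ref{elm}(ii).
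\end{proof}

It remains to relate Definition \ref{def-homeo} to contact equivalence of links. The argument is standard, and it works in any codimension.

\begin{proposition}\label{cone}
Let $X,X'\subset\C^n$ be germs of analytic sets, smooth away from the origin. Suppose that a coorientation-preserving contactomorphism of small spheres takes the link of $X$ to the link of $X'$. Then some germ of homeomorphism takes $X$ to $X'$ and is a symplectomorphism of the standard form away from the origin.
\end{proposition}

\begin{proof}
Let $V_0=x/2$ be the standard Liouville field. By Whitney's condition (b), its component $V^\perp$ normal to $X$ is $o(|x|)$. On a tubular neighborhood of $X\setminus0$, take the fiberwise linear function whose Hamiltonian field along $X$ is $-V^\perp$. Cutting it off in a thin enough tube, we get a function $F$ with $|\nabla F|\leq|x|/4$ on a small punctured ball.

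The Liouville fields $V_s=V_0+sJ\nabla F$, $0\leq s\leq1$, are transverse to all small spheres, and $V_1$ is tangent to $X$. The backward flow of $V_1$ is complete and converges to the origin. It identifies the punctured ball with the negative half of the symplectization of the boundary sphere, and $X\setminus0$ with the cone over the link. The $V_s$ induce contact forms on the sphere, and these agree on the link because $F|_X=0$. By Gray stability and isotopy extension \cite[Ch.~2]{geiges}, the contact pair for $s=1$ is isomorphic to the standard one. Do the same for $X'$, and lift the given contactomorphism to the symplectizations.
\end{proof}

\begin{example}\label{codim-two}
The links of the cusp $\{(z^2,z^3,0)\}$ and of a line in $\C^3$ are transverse knots in $S^5$. By the $h$-principle for transverse curves \cite[Ch.~14]{em} and general position, they are isotopic through transverse knots, hence by an ambient contact isotopy. Proposition \ref{cone} gives a germ of symplectic homeomorphism which takes a curve of multiplicity $2$ to a curve of multiplicity $1$. This matches the contrast between real codimensions two and four found in \cite{bo} for smooth submanifolds.
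\end{example}

Since Theorem \ref{main} allows arbitrary K\"ahler forms, it has the following global version.

\begin{corollary}
Let $h$ be a symplectic homeomorphism between K\"ahler manifolds of dimension at least two, taking a reduced divisor $D$ onto a reduced divisor $D'$. For every $x\in D$, the germs $(D,x)$ and $(D',h(x))$ have the same multiplicity and log canonical threshold, and one has rational singularities if and only if the other does.
\end{corollary}

\end{document}
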